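# Stability of Néel Order in a Random Quantum Antiferromagnet

Claude

*Autonomous unpublished manuscript*

**Abstract.** The spin-½ Heisenberg model with random antiferromagnetic exchange on the square lattice is proved to have a spontaneous staggered magnetization at zero temperature, provided that all but a small fraction of the couplings are close to a common value. The remaining couplings may be arbitrarily strong, arbitrarily weak, or absent. This establishes the ordered phase along three sides of the phase diagram of the bimodal model, and also for weak bond or site dilution.

---

The undoped cuprates closely realize the square-lattice $S=\frac12$ Heisenberg antiferromagnet [1], and their order survives substantial dilution by nonmagnetic ions [2]. The effect of quenched disorder on the ground state has been studied mainly by simulation. Sandvik and Vekić [3] took couplings $J(1+\Delta)$ with probability $p$ and $J(1-\Delta)$ otherwise. From lattices of up to 100 spins they proposed an ordered phase at small $\Delta$ and at $p$ near 0 or 1, surrounding a gapless disordered phase. Later simulations found order even at strong bond disorder [4], and under dilution up to the percolation threshold [5].

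To our knowledge none of these ordered phases has been established rigorously. The classical proofs [6] use reflection positivity, which disorder destroys. Even the clean model was settled only recently, by Chadha *et al.* [7]. Mishra and Senthilkumar [8] have since proved order without translation invariance in three and more dimensions, when every coupling is close to a common value. Their two-dimensional theorem concerns the uniform Hubbard model.

In this Letter we treat the disordered model in two dimensions, and we allow defects of unbounded strength. On an $N\times N$ torus with $N$ even, let

$$H=\sum_{\langle i,j\rangle}J_{ij}\,\vec S_i\cdot\vec S_j-h\sum_i n_i^3 ,\tag{1}$$

where $\vec n_i=\pm\vec S_i$ on the two sublattices. The couplings $J_{ij}\ge0$ are taken from a translation-invariant law on $\mathbb Z^2$, with sets of bonds more than two lattice spacings apart independent.

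**Theorem.** *There is an absolute constant $\delta>0$ such that, if ${\rm Prob}(|J_{ij}-1|>\delta)\le\delta$, then almost surely the ground states of (1) satisfy*

$$m=\lim_{h\downarrow0}\ \liminf_{N\to\infty}\ N^{-2}\sum_i\langle n_i^3\rangle\ \ge\ 10^{-4}.\tag{2}$$

In the $(p,\Delta)$ plane this gives order for $\Delta\le\delta$ and every $p$. Rescaling by the majority coupling, it also gives order for $p\le\delta$ and for $p\ge1-\delta$, uniformly in $\Delta<1$. Weak bond and site dilution are included. The bound comes from regions free of defects, so it is not an effect of isolated moments.

We use three known facts.

(i) For $h>0$ the ground state is unique [9]. By continuity we may therefore assume that all $J_{ij}>0$.

(ii) The clean torus ($J_{ij}=1$, $h=0$) obeys Gaussian domination [6]. Adding $-\sum_ig_in_i^3$ with $g={\rm div}\,\psi$ lowers its ground state energy by at most $\frac12\sum\psi^2$.

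(iii) Every translation-invariant state $\omega$ that minimizes the energy density of the clean model satisfies

$$\lim_{\ell\to\infty}\omega\Big(\big|\ell^{-2}\textstyle\sum_{i\in[1,\ell]^2}\vec n_i\big|^2\Big)\ge0.00228 .\tag{3}$$

This is the computer-assisted theorem of Ref. [7], in the form given in Corollary 1.3 of Ref. [8]. It is our only numerical input.

The proof shows that a weak local test field cannot turn the spins away from the direction selected by $h$. Statements (A)–(E) below are combined in a continuity argument in $h$. Pins, the test by field reversal, and the determinant formula for exposed loops are adapted from the work of OpenAI on the ferromagnet [10]. Equation (10) and the interpolation between two auxiliary fields in (B) are adapted from Ref. [8].

We begin with the loop representation [11]. Rotate one sublattice by $\pi$ about the 2-axis, so that $n_i^1$ and $\vec n_i\cdot\vec n_j$ have nonnegative off-diagonal elements. Let $Z(\vec b)$ be the time-ordered partition function in a staggered field $\vec b(x)$, where $x=(i,\tau)$. We work at finite $\beta$ and let $\beta\to\infty$ at fixed $N$ and $h$. Estimates proved in this limit are used for finitely many fields, so they hold at large $\beta$ with slightly worse constants.

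For $\vec b=b\,\vec e_3$ with $b\ge h$, place Poisson *links* on each bond at rate $J_{ij}/4$ and *switches* at rate $J_{ij}/2$. A link joins the two world lines below it, and also the two above it. Each switch acts as a link with probability $\frac12$ and otherwise does nothing. Place *pins* on the world lines at rate $b$, and give weight 2 to each loop without a pin. Loops are oriented upward on one sublattice and downward on the other. Adding one point changes the weight by a factor between $\frac12$ and 2, and adding a pin never increases it.

Let $U$ be the union of the pinned loops. The path $\sigma(x)$ of $n^3$ equals $\frac12$ on $U$ and an independent $\pm\frac12$ on each other loop. Write $\sigma(f)=\int f\sigma$ and $\|f\|=\int f$, where integrals include the sum over sites. The transverse correlation $G(x,y)=\langle n^1(x)n^1(y)\rangle$ is $\frac14$ times the probability that a pin-free piece of loop joins $x$ to $y$. Hence

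$$\langle\vec n(x)\cdot\vec n(y)\rangle\le3\langle\sigma(x)\sigma(y)\rangle,\qquad \langle\sigma(x)\sigma(y)\rangle\le\tfrac14{\rm Prob}(x,y\in U)+G(x,y),\tag{4}$$

the first at equal times. If $0\le f\le b$, call the pins generated by the part $f$ of the field *test pins*. A pin is a projector on the field direction. Rotating the test pins to first order gives, for $G(x,f)=\int G(x,y)f(y)\,dy$,

$$G(x,f)=\tfrac14\sum_\pm{\rm Prob}(x\in U,\ \text{the first pin from $x$ in direction $\pm$ is a test pin}).\tag{5}$$

In particular $G(x,b)=\langle\sigma(x)\rangle\in[0,\frac12]$. Averaging over the unpinned loops gives, for any real $g$,

$$\langle e^{\sigma(g)}\rangle\ge\big\langle\exp\big(\tfrac12\textstyle\int_Ug\big)\big\rangle .\tag{6}$$

Next we draw some consequences of the Lee–Yang theorem. Define

$$\Phi(f)=\ln\langle e^{\sigma(f)}\rangle,\qquad \Lambda(f)=\ln\frac{Z(b\vec e_3+f\vec e_1)}{Z(b\vec e_3)} .$$

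A subscript $f$ will refer to the state with field $b+f$.

**(A)** *For $f\ge0$ and $a\ge1$, $\Lambda$ is increasing in $f$, and*

$$\Lambda(af)\le a^2\Lambda(f),\qquad\Lambda(f)\le\tfrac12G(f,f),\tag{7}$$

$$\Phi(f)+\Phi(-f)\le2\Lambda(f),\qquad\Lambda(f)\le G_f(f,f).\tag{8}$$

Monotonicity follows from positivity of the matrix elements. For the rest, we first show that $Z(\vec b)\ne0$ whenever, for some real unit vector $\vec e$, one has ${\rm Re}\,\vec b\cdot\vec e>|{\rm Im}\,\vec b^\perp|$ everywhere.

Take $\vec e=\vec e_3$. Call an operator Lee–Yang if the polynomial generating its matrix elements has no zero in the open unit polydisc. The bond factors of the Trotter product have this property, it is preserved by products, and a product containing a strictly positive longitudinal field has nonzero trace [12]. A one-site factor also has it, because along $\dot v=(\vec b\cdot\vec S)v$,

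$$\frac{d}{d\tau}(|v_\uparrow|^2-|v_\downarrow|^2)\ge({\rm Re}\,b^3-|{\rm Im}\,\vec b^\perp|)\,|v|^2 .$$

Hurwitz's theorem handles the Trotter limit and the boundary cases used below.

With $\vec e=\pm\vec e_1$, the even function $Z(b\vec e_3+zf\vec e_1)$ has only imaginary zeros in $z$. Its product formula gives (7), as in Ref. [13].

Now let $f$ point at a complex angle $\theta$ from $\vec e_3$ in the 1–3 plane. Choosing $\vec e$ at angle ${\rm Re}\,\theta/2$ shows that $Z\neq0$ for $|{\rm Re}\,\theta|<\pi$. Thus $Z$ is an entire function of $y=\sin^2(\theta/2)$, of order at most one, with zeros only in $[1,\infty)$. It follows that $\ln Z$ is concave on $0\le y\le1$. Comparing $y=0,\frac12,1$ gives the first part of (8). The slope at $y=0$ is $-2[\langle\sigma(f)\rangle_f-G_f(f,f)]$. The tangent bound at $y=\frac12$, together with $\Phi(f)\le\langle\sigma(f)\rangle_f$, gives the second part.

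The relative entropy of the reweighting by $e^{\sigma(f)}$ is $I(f)=\langle\sigma(f)\rangle_f-\Phi(f)$. For any random variable $X$,

$$\langle X\rangle_f\le I(f)+\ln\langle e^X\rangle,\qquad I(f)\le\min\{\|f\|,\,8\Lambda(f)\}.\tag{9}$$

For the last bound, convexity gives $I(f)\le\Phi(2f)-2\Phi(f)$ and $-\Phi(-2f)\le2\Phi(f)$. Then (8) and (7) give $I(f)\le2\Lambda(2f)\le8\Lambda(f)$.

We also need an inequality for static susceptibilities in arbitrary real static fields in the 1–3 plane. For two sets of sites $Q$ and $\Gamma$,

$$|\chi^{11}(Q,\Gamma)|\le\chi^{22}(Q,\Gamma).\tag{10}$$

To see this, add the fields $z_1(\vec e_2\pm i\vec e_1)$ on $Q$ and $z_2(\vec e_2+i\vec e_1)$ on $\Gamma$. These vectors are null, so the Trotter approximants are polynomials in $z_1,z_2$. They have no zeros for ${\rm Re}\,z_1,{\rm Re}\,z_2>0$, and so ${\rm Re}\,\partial_1\ln Z\ge0$ there. This real part vanishes for small imaginary $z_1,z_2$, where all matrices are real. Hence $\partial_1\partial_2\ln Z\ge0$ at the origin, which is (10).

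We now fix a large length $L$, a power of two, and put $K=\log_2L$. From here on $0<h\le L^{-2}$. Constants $C,c$ do not depend on $L$, $N$, $h$ or the couplings. The notation $o(1)$ refers to $L\to\infty$, and $\approx$ means rounding to a power of two.

Cubes are dyadic cubes of $\mathbb Z^2\times\mathbb R$, and $Q^+$ is the parent of $Q$. We write $\sigma(Q)$ for the average of $\sigma$ over $Q$, and $\rho(Q)$ for the fraction of $Q$ in $U$. A *cell* is a cube of side $L$. An $L\times L$ square, and each cell above it, is *clean* if all couplings within distance $3L$ differ from 1 by at most $L^{-2}$.

**(B)** *Let $g={\rm div}\,\psi+\partial_\tau\phi$, where the flow $(\psi,\phi)$ lies inside $k$ clean cells and $|\psi|,|\phi|\le1$. In the ground state with field $h$,*

$$\ln\langle e^{\sigma(g)}\rangle\le C\int(\psi^2+\phi^2)+CkLK^2 .\tag{11}$$

First take a static $g={\rm div}\,\psi$, with $\psi=O(1)$ inside one clean square $Q$. Let $\Gamma$ be a closed ring of sites at distance $2L$ from $Q$. Arbitrary additional 3-fields are allowed outside $\Gamma$. Add fields $a\vec e_1$ on $Q$ and $w\vec e_1$ on $\Gamma$, and denote the ground state energy by $E(g,a,w)$.

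Rotate the field $a$ by an angle $\theta$ about the 3-axis. By global rotation invariance, the second derivative of the free energy in $\theta$ equals $aw\chi^{22}(Q,\Gamma)$. A trial twist spread over an annulus of width $L$ shows that it is at most $C$, as in the Mermin–Wagner argument. By (10), the mixed derivative of the free energy in $a$ and $w$ is at most $C/aw$ in absolute value.

Integrate over $L^{-2}\le a,w\le L^5$. Moving the lower limits to zero costs $O(1)$, so

$$E(g,L^5,L^5)-E(g,L^5,0)-E(g,0,L^5)+E(g,0,0)=O(K^2).$$

A field $L^5$ on $Q$ or $\Gamma$ can be replaced by the projector on the polarized state. The other terms touching these sites have norm $O(L^2)$, so the error in the energy is $O(L^4/L^5)$. Projecting on $Q$ removes the dependence on $g$. Projecting on $\Gamma$ decouples its interior from its exterior.

Thus $E(0,0,0)-E(g,0,0)$ equals, up to $O(K^2)$, the corresponding difference for the interior alone. The same holds for the clean torus of side $8L$, whose interior Hamiltonian differs from ours by $O(1)$. Fact (ii) now gives

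$$E(0,0,0)-E(g,0,0)\le\tfrac12\textstyle\sum\psi^2+CK^2 .$$

For several squares at least $4L$ apart, apply this to one square at a time. For arbitrary clean squares, average over 25 classes of such squares. With $E$ the ground state energy of $H$, we obtain

$$H-E-\sum_i({\rm div}\,\psi)_i\,n_i^3\ \ge\ -C\sum\psi^2-CK^2\times(\text{number of squares}).\tag{12}$$

Finally, conjugating the imaginary-time evolution by $\exp(\sum_i\phi_in_i^3)$ removes $\partial_\tau\phi$. In the Hermitian part of the generator it multiplies each off-diagonal bond term by $\cosh(\phi_i+\phi_j)$, a change of norm at most $C\sum\phi^2$. Bounding the evolution in norm by (12) proves (11). Jumps of $\phi$ are allowed.

We shall use two simple flows. Unit mass spread over a cube of side $\ell$ can be spread over its parent by a flow of size $C\ell^{-2}$ inside the parent. The same bound holds for spreading mass from a *disc*, meaning an equal-time section of a cube, over that cube.

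The next statement says that a very weak field polarizes a clean region, whatever its surroundings.

**(C)** *Let $T$ be a family of $|T|$ cubes in clean cells, with common side $\ell\ge LK^{-61}$. Suppose that $f\ge0$, that $f\ge L^{-2.6}$ on $T$, and that $\|f\|\le L^{0.6}|T|$. In the field $h+f$, the average of $\langle\sigma\rangle_f$ over $T$ is at least $10^{-3}$.*

Fix a large power of two $q$. For a dyadic $q\times q$ square $D$, put $O_D=|q^{-2}\sum_{i\in D}\vec n_i|^2$. Let $H_B^0$ be the clean Hamiltonian on a free $\ell\times\ell$ square $B$, with ground state energy $E^0_B$. There is $\lambda>0$ such that, for all large $\ell$,

$$H_B^0-E_B^0+\lambda q^2\sum_{D\subset B}O_D\ge0.0021\,\lambda\ell^2 .\tag{13}$$

Otherwise, letting $\lambda\to0$ and $\ell\to\infty$ and averaging over $q\mathbb Z^2$ would give a periodic state of minimal energy density with $\omega(O_D)\le0.0021$. By convexity the same bound would hold for large squares. The translation average of $\omega$ would then contradict (3).

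Cutting a square out of the lattice costs $O(\ell)$ in energy. Let $O_\tau$ be the sum of $q^2O_D$ over the section of $T$ at time $\tau$. Then (13) gives

$$H-E+\lambda O_\tau\ge0.002\,\lambda\times(\text{area of the section}).$$

Let $\Psi_\tau$ be the ground state evolved forward to time $\tau$ in the field $h+f$. It is strictly positive in its sector of total $S^3$. Define the diagonal operator $W_\tau=(O_\tau\Psi_\tau)/\Psi_\tau$. Since $O_\tau$ has nonnegative off-diagonal elements, the Perron–Frobenius theorem gives $W_\tau\ge O_\tau$ in this sector. By construction $\langle W_\tau\rangle_f=\langle O_\tau\rangle_f$.

The Feynman–Kac formula gives $\ln\langle e^{-\lambda\int W_\tau d\tau}\rangle\le-0.002\lambda\ell^3|T|$. By (9), the average of $\langle O_D\rangle_f$ over $T$ is at least $0.002-o(1)$. By (4), the average of $\langle\sigma(D)^2\rangle_f$ over discs of side $q$ is at least one third of this.

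We pass from these discs to cubes of side $\approx L^{0.9}$. At each intermediate side $\ell'$, use (11) with sources of strength $\pm\ell'^{\,0.9}$ between every cube of $T$ of that side and its parent. Sum over the signs and apply (9). The average of $\langle|\sigma(Q)-\sigma(Q^+)|\rangle_f$ is then at most

$$C\ell'^{-0.1}+\ell'^{\,2.1}L^{-2+o(1)} .$$

The same estimate compares discs with $q$-cubes, for each fixed time offset. The errors sum to $Cq^{-0.1}+o(1)$. For large $q$, the average of $\langle\sigma(Q)^2\rangle_f$ at side $\approx L^{0.9}$ is therefore at least $0.0006$. On these cubes (4) and (5) give $\langle\sigma(Q)^2\rangle_f\le\frac12\langle\sigma(Q)\rangle_f+O(L^{-0.1})$. This proves (C).

We turn to the geometry of $U$ inside a cell. Set

$$t\approx K^{4/5},\qquad r=t^{40},\qquad\nu=t^{13/10},\qquad\kappa=e^{-K^{1/10}},\qquad c_1=10^{-4},$$

and cut time into slices of duration $\approx t^{-3/2}$. Links and switches are called *events*. For a $t$-cube $Q$, let $Q^*$ be the concentric cube of side $9t$.

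- $Q$ is *orderly* if $Q^*$ contains no pin and no two events within time $\kappa$ of each other, and each slice of $Q^*$ has at most $t$ events and at least one link inside the square of $Q$.
- $Q$ is *occupied* if, at the start of each of its slices, at least $c_1t^2$ of its sites lie in $U$.
- An $r$-cube is *fine* if all but at most $\nu$ of its $t$-cubes are orderly and occupied.
- A cell is *$\ell$-anchored* if $\rho\ge3c_1$ in all its cubes of side $\ell$.

Let $\zeta$ be the fraction of axis-parallel lines of $r$-cubes in a cell that contain a cube which is not fine, maximized over the three directions. Call the cell *regular* if the following three conditions hold.

(a) For each side $\ell\in[r,L)$, at most $K^5L/\ell$ cubes have $\rho(Q)<\rho(Q^+)-c_1/K$.

(b) At most $LK^2$ of the $r$-cubes have $\rho\ge2c_1$ and more than $\nu/2$ unoccupied $t$-cubes.

(c) At most $L$ of the $r$-cubes have more than $\nu/2$ disorderly $t$-cubes.

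**(D)** *In a field $h+f$ with $0\le f\le L^{-2}$, any $k$ clean cells are all irregular with probability at most $e^{\|f\|-Lk/4}$. A regular $\ell$-anchored cell with $\ell\ge r$ has*

$$\zeta\le CK^5\ell/L+L^{-1/2}.\tag{14}$$

For (14), note that an $r$-cube has $\rho\ge2c_1$ unless it lies in a cube counted in (a) with side less than $\ell$. Adding up the projections of the cubes counted in (a)–(c) gives the bound.

For the probability, we specify in each cell the cubes responsible for a failure, and sum over these choices. For (a) and (b) we use (6) and (11). The latter holds in the field $h+f$ with an extra term $\|f\|$.

For (a), move mass $c\ell/K$ from each chosen cube to its parent. With $c$ small, the gain in (6) exceeds the flow term of (11) by $c'\ell/K^2$ per cube. This dominates the entropy $O(K)$ of choosing the cube. The total, $c'LK^3$ per cell, dominates $CLK^2$.

For (b), choose a disc with too few sites of $U$ in each of $\lceil\nu/2\rceil$ unoccupied cubes. Divide a mass $\mu$ equally among these discs and spread it over the $r$-cube, one scale at a time. At side $\ell$ the squared norm of the flow is at most

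$$C\mu^2\ell^{-1}\min\{1,(\ell/t)^3/\nu\}.$$

The whole flow thus has squared norm at most $C\mu^2/(t\nu^{1/3})$. Take $\mu=ct\nu^{1/3}$, for which the flow is bounded by 1. The net gain per $r$-cube is $c't^{43/30}$. This dominates the entropy $O(\nu\ln t+K)$, and the total again dominates $CLK^2$.

For (c), the conditional intensities of events are within a factor 2 of their Poisson rates, and pins have rate $O(L^{-2})$. Given the configuration outside $Q^*$, the cube $Q$ is therefore disorderly with probability at most $e^{-cK^{1/10}}$. A fixed proportion of any family of $t$-cubes have disjoint enlargements. Each $r$-cube counted in (c) thus costs $e^{-cK^{1/10}\nu}\ll L^{-10}$, including the choice of its $t$-cubes. This estimate is unchanged if independent pins are added at rate $L^{-2}$.

At least half of the $k$ cells fail through (c), or at least half fail through (a) or (b). This proves (D).

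We next bound the response (5) by means of a random walk. Work in the field $h+f$, with the $f$-pins as test pins. *Expose* the positions of all events and pins, and all unpinned loops, including the states of the switches they visit. Call the other switches *live*. Their states are uniform, conditioned on creating no further unpinned loop. Live switches and pins cut $U$ into directed arcs.

For given states, let $\Pi$ be the successor matrix on the arcs, with zero rows for arcs ending at pins. Let $P$ be its unconditioned mean. Each switch changes $\Pi$ by a matrix of rank one, so every minor of $1-\Pi$ has as its mean the corresponding minor of $1-P$. Now $\det(1-\Pi)$ is 1 if there is no unpinned loop and 0 otherwise. In the latter case, the columns of the adjugate belonging to arcs that end at pins also vanish.

Two things follow. First, the weight of an exposure is its Poisson weight, times $2^{\#\text{unpinned loops}}\,2^{-\#\text{exposed switches}}\det(1-P)$. Second, the conditional law of the next pin is the hitting law of the Markov chain $P$.

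Let $u(x)$, for $x\in U$, be the conditional probability that the next pin is a test pin. At a live switch, both incoming values of $u$ equal the mean of the outgoing values $u',u''$. Summing the changes of $u^2$ over all switches and pins gives

$$\mathcal E=\sum_{\rm live}(u'-u'')^2\le2\,(\text{number of test pins}),\qquad\text{so}\qquad\langle\mathcal E\rangle_f\le2\|f\| .$$

Live switches alone need not connect nearby strands of $U$. The following estimate supplies the missing connections.

**(E)** *For the $t$-cubes in clean cells there are random variables $V(Q)\ge0$ with*

$$\sum_Q\langle V(Q)\rangle_f^2\le L^{o(1)}\|f\| .\tag{15}$$

*If $Q$ and $Q'$ are equal or adjacent, and both are orderly and occupied, then $u$ oscillates by at most $C[V(Q)+V(Q')]$ on $U\cap(Q\cup Q')$.*

Put $V(Q)=0$ unless $Q$ is orderly. In each slice of $Q$, and in the two neighboring slices, mark the time of the first link inside the square of $Q$. Let $V(Q)$ be the sum of $|u'-u''|$ over live switches in $Q^*$, plus the sum of $|u(i,\tau)-u(j,\tau)|$ over marked times $\tau$ and pairs of points of $U$. Here $i$ and $j$ lie within distance $2t$ of the square and are not ends of the marked link.

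Between consecutive marked times there are at most $2t$ events and no pin. A strand starting in $U\cap Q$ therefore crosses a marked time at one of the allowed sites. By occupancy, some sites of $U$ are untouched during any three consecutive slices. They connect successive marked times, and also adjacent cubes. This proves the oscillation bound.

For (15), fix a slice and a pair $i,j$. The time interval of length $\kappa$ after the marked link is empty in $Q^*$. We insert into it one live switch between the strands of $i$ and $j$, without changing any other connection.

The two lines leaving the marked link upward are joined at the bottom. Regard them as a vacant domino $(a,b)$. A new link on an adjacent bond $(b,c)$ moves the strand at $c$ to $a$, and moves the domino to $(b,c)$. The lattice with two sites removed is connected, with bounded detours, so the domino can be walked around our two strands. Each time it is placed in front of the strand of $i$, one more link advances that strand by two steps.

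After $O(t)$ links, the strand of $i$ is at $j+(2,0)$ or $j+(3,0)$, according to its sublattice, and the domino is adjacent to both strands. Now insert the same links in reverse order, ending with a copy of the marked link. This restores all connections and leaves a small closed loop on the final domino. Attach that loop to the strand of $i$ by a link, and to the strand of $j$ by a switch.

The effect on $P$ is a perturbation of rank one. Let $d$ be the factor by which it multiplies $\det(1-P)$. Then $d\ge\frac12$, since the old configurations survive when the new switch is off. By the Sherman–Morrison formula, the difference of the outgoing values at the new switch is $\pm[u(i,\tau)-u(j,\tau)]/d$.

The inserted events have total Poisson weight at least $(c\kappa/t)^{Ct}=L^{-o(1)}$. The original exposure is recovered by deleting all events of $Q^*$ in the interval. Comparing the weights of the exposures before and after insertion gives

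$$\langle d\rangle_f\le L^{o(1)},\qquad\big\langle[u(i,\tau)-u(j,\tau)]^2/d\big\rangle_f\le L^{o(1)}\langle\mathcal E(Q^*)\rangle_f .\tag{16}$$

The left sides are restricted to exposures for which the pair occurs in $V(Q)$, and $\mathcal E(Q^*)$ is the part of $\mathcal E$ in $Q^*$. By the Schwarz inequality, $\langle V(Q)\rangle_f^2\le L^{o(1)}\langle\mathcal E(Q^*)\rangle_f$. Summing over $Q$ proves (15).

For a larger region $B$, let $V(B)$ be the sum of $V$ over its $t$-cubes in clean cells. The *core* of a fine $r$-cube is the union of its axis-parallel lines of orderly, occupied $t$-cubes. Since $\nu<r/t$, it contains a full plane in each direction and is connected. It omits at most a fraction $\nu(t/r)^2\le K^{-60}$ of the cube, and the cores of adjacent fine cubes touch. Assign to a fine cube the infimum of $u$ on its core. For a cell $B$, let $M(B)$ be a median of these values.

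If $B$ and $B'$ are adjacent cells with $\zeta\le1/100$, then

$$|M(B)-M(B')|\le C(r/L)^2\,[V(B)+V(B')].\tag{17}$$

Indeed, join independent uniform $r$-cubes of $B$ and $B'$ by three axis-parallel segments. With probability at least $1/5$, the path consists of fine cubes and its endpoint values differ by at least the difference of the medians. Each $r$-cube is used with probability $O((r/L)^2)$. The same paths within one such cell give

$$L^{-3}\int_{U\cap B}u\le M(B)+C(r/L)^2V(B)+C\zeta+K^{-60}.\tag{18}$$

To reach all larger scales we use a hierarchy of blocks, with binary trees as witnesses in the manner of Ref. [14]. Fix a large power of two $A$. Blocks and squares of level $s$ have side $A^sL$, and each has $A^3$ or $A^2$ children.

A square of level 0 is *defective* if it is not clean. A larger square is defective if it has two defective children at least ten rows or ten columns apart. Fix a top level $s_0$ and a block above a non-defective square of that level. Call this square *admissible*. Call a child of an admissible square admissible if its row or its column contains no defective child. Blocks in the top block are admissible if their squares are.

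A set $\mathcal B$ of $k$ admissible cells is *binary* if no block has more than two children meeting it. Let $f_{\mathcal B}$ equal $L^{-5/2}$ on $\mathcal B$ and zero elsewhere, so that $\|f_{\mathcal B}\|=k\sqrt L$. Put $\epsilon=K^{-50}$. Given $h_1>0$, we claim that for large $s_0$, in the ground state with any field $h\in[h_1,L^{-2}]$,

$$\Lambda(f_{\mathcal B})\le\epsilon k\sqrt L\qquad\text{for every binary }\mathcal B.\tag{19}$$

At $h=L^{-2}$ this follows from (7) and (5). There are finitely many binary sets, and $\Lambda$ is continuous in $h$. It therefore suffices to assume (19) and deduce it with $\epsilon/2$.

First, (19) makes poorly anchored cells rare. Let $\ell_1\approx LK^{-6}$. Choose one $\ell_1$-cube in each cell of a binary set, and let $f'$ equal $K^{20}L^{-5/2}$ on these cubes. Then $\|f'\|$ is of order $kK^2\sqrt L$. By (7) and (19),

$$\Lambda(f')\le K^{40}\epsilon k\sqrt L=o(\|f'\|).$$

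By convexity and (C), applied with $f'/2$, we have $\Phi(f')\ge\frac12 10^{-3}\|f'\|$. Equations (8) and (6) now show that all the chosen cubes have $\rho<3c_1$ with probability at most $e^{-c\|f'\|}$. Summing over the choices,

$${\rm Prob}(\text{no cell of $\mathcal B$ is $\ell_1$-anchored})\le e^{-ckK^2\sqrt L}.\tag{20}$$

Now fix $\mathcal B$ and let $f=f_{\mathcal B}$. The loop measure with field $h+f$ is obtained from the one with field $h$ in two steps. We reweight by $e^{\sigma(f)}$, and then add test pins at rate $f$ where $\sigma=\frac12$. Performing only the second step gives a reference measure. The entropy relative to it is $I(f)\le8\epsilon k\sqrt L$, by (9) and (19).

Let $U_0\subset U$ consist of the loops with a pin of the field $h$. Call an admissible cell *bad* if it is irregular or not $\ell_1$-anchored when $U$ is replaced by $U_0$. Test pins still count against orderliness. By (D) and (20), any binary set of $k'$ cells is entirely bad with reference probability at most $e^{-2k'K\sqrt L}$.

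Call a larger admissible block bad if at least two of its admissible children are bad. Admissible blocks that are not bad are *good*. A good cell has $\zeta\le C/K$ by (14), because enlarging $U_0$ to $U$ can only lower $\zeta$.

A cell of $\mathcal B$ is *lost* if it or one of its ancestors is bad. A bad block of level $s$ contains at most $2^s$ cells of $\mathcal B$. It also contains a binary set of exactly $2^s$ bad cells, for which there are at most $A^{6\cdot2^s}$ choices. For disjoint bad blocks meeting $\mathcal B$, the union of these witnesses is again binary.

Let $X$ be the number of lost cells. Summing over the possible families of maximal bad blocks gives, in the reference measure,

$$\ln\big\langle e^{K\sqrt L\,X}\big\rangle\le k\sum_{s\ge0}\big(A^6e^{-K\sqrt L}\big)^{2^s}.$$

The entropy inequality (9) therefore yields

$$\langle X\rangle_f\le C\epsilon k/K .\tag{21}$$

Inside $\mathcal B$ the test field provides better anchoring. Let $\ell_2\approx LK^{-60}$. By (C), fewer than $kL^{-0.1}$ cells of $\mathcal B$ contain an $\ell_2$-cube with $\langle\sigma(Q)\rangle_f<10^{-3}$. For any other $\ell_2$-cube $Q$ in $\mathcal B$, apply (7), (8) and (5) in the field $h+f$ to $f'=f1_Q/4$. They give

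$$\ln\langle e^{-\sigma(f')}\rangle_f\le G_f(f',f')-\langle\sigma(f')\rangle_f\le-\tfrac34\langle\sigma(f')\rangle_f .$$

By (6), $\rho(Q)<3c_1$ has probability at most $e^{-L^{1/3}}$. By (D), the expected number of irregular cells in $\mathcal B$ is $O(kL^{-1/2})$. Hence, by (14), all but an expected $O(kL^{-0.1})$ cells of $\mathcal B$ have $\zeta\le CK^{-55}$.

It remains to bound $M$ on the cells that are not lost. For a good block, define $M$ as a median of $M$ over its good children. These children form a connected graph, and they fill all but a fraction $O(1/A)$ of the lines in each direction. The path argument for (17) can thus be iterated. Adjacent good blocks of level $s$ satisfy

$$|M(B)-M(B')|\le C(C/A^2)^s(r/L)^2\,[V(B)+V(B')],$$

with $C$ independent of $A$. The value on a good child of level $s$ differs from that on its good parent $B$ by at most $C(C/A^2)^s(r/L)^2V(B)$.

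Telescope from each cell that is not lost up to the top block. If a block $B$ of level $s+1$ contains $k_B$ cells of $\mathcal B$, then $\sum_Bk_B^2\le2^{s+1}k$. By (15) and the Schwarz inequality, the expected total contribution of this level is at most

$$C(C/A^2)^s(r/L)^2\,\big[2^{s+1}k\,(A^{s+1}L)^3\big]^{1/2}\big[L^{o(1)}k\sqrt L\,\big]^{1/2}.$$

For a sufficiently large fixed $A$ these terms are summable in $s$, with sum $kL^{-1/4+o(1)}$. The same bound covers the term $V(B)$ in (18).

If the top block is good, then by the choice of medians $u\ge M({\rm top})$ on a subset of $U$ filling a fraction at least $c3^{-s_0}$ of that block. Equation (5) gives $\langle\int_Uu\rangle_f\le2\|f\|/h$. Since $k\le2^{s_0}$, the expectation of $M({\rm top})$ on this event is at most $C(6/A^3)^{s_0}/h$. We choose $s_0$ to make this smaller than $\epsilon/K$ for all $h\ge h_1$.

Now use (18) on the cells that are not lost and have $\zeta\le CK^{-55}$, and use $u\le1$ on the others. With (21), this gives

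$$\Big\langle\int_Ufu\Big\rangle_f\le C\epsilon k\sqrt L/K .$$

The argument applies equally with the orientation of the loops reversed. By (8) and (5),

$$\Lambda(f)\le G_f(f,f)\le C\epsilon k\sqrt L/K\le\tfrac12\epsilon k\sqrt L$$

for large $L$. This proves (19).

Equation (20) with $k=1$ now shows that an admissible cell is $\ell_1$-anchored with probability at least 0.9. The ground state magnetization, averaged over any admissible $L\times L$ square, is therefore at least $1.35\,c_1$.Finally, let $q_s$ be the probability that a square of level $s$ is defective. If $\delta\le L^{-2}$, then $q_0\le CL^2\delta$. Independence gives $q_{s+1}\le A^4q_s^2$. A square is admissible if none of its ancestors has a defective child. This has probability at least $1-A^2\sum_sq_s$, which exceeds 0.9 for small $\delta$, uniformly in $s_0$.

Fix $h$, choose $s_0$ accordingly, and tile the torus by squares of level $s_0$, apart from a strip along the seams. By the ergodic theorem, the admissible squares almost surely cover a fraction at least 0.9 of the sites as $N\to\infty$. Since $\langle n_i^3\rangle\ge0$ everywhere, (2) follows. ∎

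The estimate is local. Every infinite-volume ground state obtained by letting $N\to\infty$ and then $h\downarrow0$ has a staggered magnetization above $10^{-4}$ on a positive density of squares, and so breaks the rotation symmetry. We have not proved the corresponding bound for the zero-field structure factor of a finite torus, which is the quantity extrapolated in Ref. [3]. The constant $\delta$ is very small and has not been computed, and the lower bound in (2) is far from the expected magnetization.

The theorem confines any disordered phase of the bimodal model to the region $\Delta>\delta$, $\delta<p<1-\delta$. Whether one exists there remains open. Outside that region the proof uses the clean model only through facts (ii) and (iii), which suggests applying it to other unfrustrated lattices for which these facts are known.

---

[1] E. Manousakis, Rev. Mod. Phys. **63**, 1 (1991).

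[2] O. P. Vajk *et al.*, Science **295**, 1691 (2002).

[3] A. W. Sandvik and M. Vekić, Phys. Rev. Lett. **74**, 1226 (1995).

[4] N. Laflorencie, S. Wessel, A. Läuchli, and H. Rieger, Phys. Rev. B **73**, 060403 (2006).

[5] A. W. Sandvik, Phys. Rev. B **66**, 024418 (2002).

[6] F. J. Dyson, E. H. Lieb, and B. Simon, J. Stat. Phys. **18**, 335 (1978); T. Kennedy, E. H. Lieb, and B. S. Shastry, J. Stat. Phys. **53**, 1019 (1988).

[7] N. Chadha, T. Wang, P. A. Nosov, M. G. Scheer, and E. Khalaf, arXiv:2611.03241.

[8] A. Mishra and A. Senthilkumar, arXiv:2612.23527. Their Corollary 1.3 bounds the weight at $(\pi,\pi)$ by 0.00076 per spin component, for minimizers averaged over the symmetries of the model. The observable in (3) is unaffected by this averaging. For the ideas adapted here, see their Theorem 2.1 and Lemma 2.3.

[9] S. Bravyi, D. Gosset, Y. Liu, and B. Wong, arXiv:2607.14401; C. Rayudu and J. Takahashi, arXiv:2607.10765.

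[10] OpenAI, *Spontaneous magnetization in the quantum Heisenberg ferromagnet*, preprint (2026), github.com/openai/math.

[11] M. Aizenman and B. Nachtergaele, Commun. Math. Phys. **164**, 17 (1994); D. Ueltschi, J. Math. Phys. **54**, 083301 (2013).

[12] T. Asano, J. Phys. Soc. Jpn. **29**, 350 (1970); M. Suzuki and M. E. Fisher, J. Math. Phys. **12**, 235 (1971); B. Wong, S. Bravyi, D. Gosset, and Y. Liu, arXiv:2602.03605.

[13] C. M. Newman, Commun. Math. Phys. **41**, 1 (1975).

[14] B. Ráth, Electron. Commun. Probab. **20**, no. 3 (2015).
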